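\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\CP}{C_{\mathrm P}}
\newcommand{\CLS}{C_{\mathrm{LS}}}

\title{Rapid mixing of stochastic billiards in arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract:}
The stochastic billiard, or shake-and-bake algorithm, is a standard Markov chain for sampling the boundary of a convex body. It was proposed for polytopes in 1991, but the known polynomial bound on its mixing time needs an upper bound on curvature, which no polytope satisfies. We prove rapid mixing for every convex body in $\R^d$, $d\ge3$. The absolute spectral gap is at least a universal constant times $r^2/(d^2\CP)$, where $r$ is the inradius and $\CP$ is the Poincar\'e constant of the body, and this order is attained. In particular the worst relaxation time over isotropic bodies has order $d^2$. We also bound the mixing time without a warm start, and extend the gap estimate to other reflection laws that preserve the boundary flux. The proof integrates by parts along flights, and uses a double-layer potential to compensate for the absence of randomness in the interior.

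\medskip
{\bf Keywords:} Convex body; Knudsen random walk; Markov chain Monte Carlo; Piecewise-deterministic Markov process; Shake-and-bake; Spectral gap.

\section{Introduction}

Markov chains that move along straight lines are widely used for sampling under convex constraints. When the target is the uniform distribution on the \emph{boundary} of a convex body, the natural chain of this type is the \emph{stochastic billiard}. It goes back to Knudsen's model of a rarefied gas and was used as a search strategy in \cite{LR}. Boender et al.\ \cite{Boender} introduced it, under the name running shake-and-bake, as a sampler for the boundary of a polytope.

The chain is simple to describe. A particle on the boundary picks an inward direction, with density proportional to the cosine of the angle to the normal. It flies in that direction until it meets the boundary again, and the point of impact is the next state. There is no step size and no rejection.

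Convergence to the uniform distribution is known in great generality \cite{Boender,Evans,CPSV}, but those arguments do not give rates polynomial in the dimension. Dieker and Vempala \cite{DV} obtained such a rate for bodies whose curvature is bounded above. Their bound is infinite as soon as the body has an edge or a corner. To our knowledge it has remained open whether the stochastic billiard mixes in polynomial time on polytopes, or on general convex bodies, although new variants of it continue to be proposed \cite{BSB}. By contrast, samplers for the \emph{interior} need no smoothness, and their warm-start mixing time on isotropic bodies is essentially $d^2$; see \cite{KLS97,LV06,Zhang}.

Here we settle this problem. For a convex body in $\R^d$, $d\ge3$, with inradius $r$ and Poincar\'e constant $\CP$, we show that the relaxation time of the stochastic billiard is
\[
O\big(d^2\CP/r^2\big),
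\]
and that boxes attain this order. Together with the recent proofs of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL,BK}, this gives $O(d^2)$ for every isotropic body. A related bound, in terms of the log-Sobolev constant, holds when the chain is started by casting a ray from an arbitrary interior point.

Our starting point is the treatment of boundaries by Chevallier, Power, Wang and Fearnhead \cite{CPWF}. They integrate the generator of a piecewise-deterministic Markov process by parts along each line of flight. What remains is a surface integral against the flux of particles, and this vanishes when the boundary kernel preserves the flux. They conclude that the target is invariant. We use the same computation to obtain rates: for well-chosen test functions the surface integral is bounded by the Dirichlet form of the chain. The normal vector is never differentiated, so curvature plays no part.

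One of our test functions is built from a Neumann problem, a device that we take from hypocoercivity \cite{DMS,EGKM}. Related arguments give sharp rates for billiards whose velocity is refreshed in the interior \cite{EL,LPST}, and a spectral gap for hit-and-run \cite{KV}. In all of these, randomness in the interior controls how a function depends on the velocity at a given point. The stochastic billiard has no such randomness, and this is the main difficulty. We overcome it with an inequality for the double-layer potential, which bounds the dependence on the velocity \emph{inside} the body by the size of the potential \emph{outside} it.

Section~\ref{sec:basic} defines the chain and collects known facts. Section~\ref{sec:framework} contains the integration by parts and the double-layer inequality. We bound the spectral gap in Section~\ref{sec:gap}, remove the warm start in Section~\ref{sec:cold}, and treat other boundary kernels in Section~\ref{sec:kernels}. Section~\ref{sec:disc} discusses what is left open. Three auxiliary proofs are given in the appendices.

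\section{Stochastic billiard basic properties}\label{sec:basic}

\subsection{Construction}

Let $K\subset\R^d$ be a compact convex set with non-empty interior. Unless stated otherwise $d\ge3$. Write $|K|$ for its volume, $r$ for its inradius and $D$ for its diameter. Let $\sigma$ be surface measure on $\partial K$, and put $S=\sigma(\partial K)$ and $\bar\sigma=\sigma/S$. The letters $c,C$ denote positive universal constants, which may change from line to line.

Almost every $x\in\partial K$ is \emph{regular}, meaning that it has a unique outer unit normal $n(x)$. We put the origin at the centre of a largest inscribed ball. Then
\begin{equation}\label{eq:geom}
r\le\langle x,n(x)\rangle\le|x|\le D,\qquad rS\le d\,|K|\le DS,
\end{equation}
where the second statement follows from the first by the divergence theorem.

It is convenient to generate directions from Gaussian velocities. Let $p$ be the standard Gaussian measure on $\R^d$ and let $c_0=(2\pi)^{-1/2}$. As in \cite{CPWF}, the \emph{flux law} at a regular point $x$ is
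\[
l_x(\mathrm dv)=c_0^{-1}\langle v,-n(x)\rangle_+\,p(\mathrm dv).
\]
Given $x$ and an inward velocity $v$, set
\[
\tau=\max\{t:x+tv\in K\},\qquad y=x+\tau v .
\]
The stochastic billiard moves from $x$ to $y$, with $v\sim l_x$. Its transition operator is $Pf(x)=\int f(y)\,l_x(\mathrm dv)$.

Under $l_x$ the direction $v/|v|$ has the cosine law and is independent of $|v|$. The mean of $1/|v|$ under $l_x$ is
\[
\kappa=\Big(\int|v|\,p(\mathrm dv)\Big)^{-1}\le(d-1)^{-1/2},
\]
since $|v|$ has variance at most $1$ under $p$. In particular $d\kappa^2\le3/2$.

\subsection{The flux measure}

Define the \emph{flux measure} $\mu(\mathrm dx,\mathrm dv)=c_0\,\sigma(\mathrm dx)\,l_x(\mathrm dv)$. For $b\in\R^d$, splitting $v$ into its normal and tangential parts gives
\begin{equation}\label{eq:moments}
\begin{split}
c_0\int\langle v,b\rangle\,l_x(\mathrm dv)&=-\tfrac12\langle b,n(x)\rangle,\\
c_0\int\langle v,b\rangle^2\,l_x(\mathrm dv)&=c_0\big(|b|^2+\langle b,n(x)\rangle^2\big)\le|b|^2 .
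\end{split}
\end{equation}

We use the following convention throughout. At a point $z\in\R^d$, the symbol $\E$ denotes the average over $v\sim p$. Inside $\E$, the letters $x$ and $y$ denote the points at which the oriented line $z+\R v$ enters and leaves $K$. We also write $\omega$ for the area of the unit sphere, and
\[
a(x,z)=\langle x-z,n(x)\rangle ,
\]
which is non-negative for $z\in K$. The next lemma is classical integral geometry \cite{Santalo}. Appendix~\ref{app:flux} proves it without assuming smoothness.

\begin{lemma}\label{lem:flux}
The following hold for $d\ge2$.
\begin{enumerate}[label=(\roman*)]
\item The reversal $(x,v)\mapsto(y,-v)$ preserves $\mu$.
\item The map $(x,v,t)\mapsto(x+tv,v)$, $t\in\R$, carries $\mu\otimes\mathrm dt$ to the restriction of $\mathrm dz\,p(\mathrm dv)$ to those pairs whose line meets the interior of $K$.
\item For any $z\in\R^d$, the expected number of times that a uniformly random open ray from $z$ meets a Borel set $U\subset\partial K$ is
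\[
\frac1\omega\int_U\frac{|a(y,z)|}{|y-z|^d}\,\sigma(\mathrm dy).
\]
\item For a Borel function $g$ on $\partial K\times\partial K$ that is bounded or non-negative,
\[
\int_K\E[g(x,y)]\dif z=\kappa\int|x-y|\,g\dif\mu
=\frac1\omega\iint g\,\frac{a(x,y)a(y,x)}{|x-y|^d}\,\sigma(\mathrm dx)\sigma(\mathrm dy).
\]
\end{enumerate}
\end{lemma}

By (iii) the chain almost surely stays among regular points. By (i), $P$ is self-adjoint on $L^2(\bar\sigma)$. Its \emph{absolute spectral gap} $\gamma$ is one minus its norm on functions of mean zero.

We write $\|\cdot\|_q$ for the norm of $L^q(\bar\sigma)$ and $(\cdot,\cdot)$ for the inner product of $L^2(\bar\sigma)$. The unnormalised norms of $L^2(K,\mathrm dz)$ and $L^2(\sigma)$ are $\|\cdot\|_K$ and $\|\cdot\|_{\partial K}$. Since $2c_0<1$,
\begin{equation}\label{eq:I}
\I_\pm(f):=\int\big(f(y)\pm f(x)\big)^2\dif\mu=2c_0S\,(f,f\pm Pf)\le S\,(f,f\pm Pf).
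\end{equation}

\subsection{Review: functional inequalities on convex bodies}

Let $\CP$ and $\CLS$ be the smallest constants such that, under the uniform distribution on $K$, all smooth $g$ satisfy
\[
\mathrm{Var}(g)\le\frac{\CP}{|K|}\|\nabla g\|_K^2,\qquad
\mathrm{Ent}(g^2)\le\frac{2\CLS}{|K|}\|\nabla g\|_K^2 .
\]
Let $\Lambda$ be the largest eigenvalue of the covariance matrix of that distribution. Then $\Lambda\le\CP\le\CLS$, and $\CP\le D^2/\pi^2$ by \cite{PW}. Klartag \cite{Klartag} proved $\CP\le C\Lambda\log d$, and the preprints \cite{BKL,BK} prove $\CP\le C\Lambda$. We use the last two bounds only to interpret our theorems.

A body is \emph{isotropic} if it has barycentre $0$ and identity covariance. By \cite[Theorem 4.1]{KLS95} it then contains the unit ball and lies in the ball of radius $d+1$. Also, a ball minimises the second moment among sets of given volume, so $d\Lambda\ge dr^2/(d+2)$. Hence, for every $K$,
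\begin{equation}\label{eq:radii}
D\le2(d+1)\sqrt\Lambda\le\tfrac83d\sqrt{\CP},\qquad
\sqrt d\,r\le(d+1)\sqrt\Lambda\le\tfrac43d\sqrt{\CP}.
\end{equation}

Let $\Delta$ be the Neumann Laplacian of $K$. For $s>0$, let $\Pi_s$ be the orthogonal projection of $L^2(K)$ onto the eigenfunctions of $-\Delta$ with eigenvalue strictly below $1/s$. Thus $\Pi_{\CP}$ is the projection onto constants.

\begin{lemma}\label{lem:neumann}
Let $\psi\in L^2(K)$ satisfy $\Pi_s\psi=0$. There is a gradient field $\xi\in H^1(K;\R^d)$ such that $\mathrm{div}\,\xi=\psi$, $\langle\xi,n\rangle=0$ on $\partial K$, and
\[
\|\xi\|_K\le\sqrt s\,\|\psi\|_K,\qquad\|\nabla\xi\|_K\le\|\psi\|_K .
\]
Here matrices carry the Frobenius norm.
\end{lemma}
\begin{proof}
Take $\xi=\nabla u$, where $u$ solves the Neumann problem $\Delta u=\psi$. The first bound follows from the eigenfunction expansion. The second is the $H^2$ estimate for convex domains \cite[Sections 3.1--3.2]{Grisvard}. On a smooth convex domain it holds with constant $1$ because the boundary term in Reilly's formula has a sign. In general one solves on smooth convex domains decreasing to $K$, with $\psi$ extended by zero, and takes a weak limit in $H^2(K)$.
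\end{proof}

\begin{lemma}\label{lem:lsi}
We have $D^2\le45\,d\,\CLS$. Moreover, for $g\in L^2(K)$ and $s>0$,
\[
\frac{\|\Pi_sg\|_K^2}{|K|}\le2^{\CLS/s}\Big(\frac1{|K|}\int_K|g|^{3/2}\dif z\Big)^{4/3}.
\]
\end{lemma}
\begin{proof}
Both parts follow from standard consequences of the log-Sobolev inequality \cite[Chapter 5]{BGL}. First, a $1$-Lipschitz function exceeds its mean by $t$ with probability at most $\exp(-t^2/(2\CLS))$. Consider the coordinate along a diameter, oriented so that it exceeds its mean by at least $D/2$ at an endpoint $x$. It exceeds its mean by at least $D/4$ on $x+\frac14(K-x)$. Hence $4^{-d}\le\exp(-D^2/(32\CLS))$.

Second, by Gross's theorem $e^{t\Delta}$ is a contraction from $L^{3/2}$ to $L^2$ of the uniform distribution when $e^{2t/\CLS}=2$. Combine this with $\|\Pi_sg\|_K^2\le e^{2t/s}\|e^{t\Delta}g\|_K^2$.
\end{proof}

\section{A general framework for functions on the boundary}\label{sec:framework}

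In this section $f$ is a bounded Borel function on $\partial K$, and $\delta=f(y)-f(x)$. We extend $f$ into $K$ along flights and show that, up to an error controlled by $\I_-(f)$, the extension is a slowly varying function of position alone.

\subsection{Integration by parts along flights}

The following is the boundary computation of \cite[Theorems 2 and 3]{CPWF}, applied to the product of $\langle v,\xi(z)\rangle$ and a function that is constant on each flight.

\begin{lemma}\label{lem:ibp}
For bounded Borel $g$ on $\partial K\times\partial K$ and $\xi\in H^1(K;\R^d)$,
\[
\int_K\E\big[g(x,y)\,\langle v,\nabla\xi(z)v\rangle\big]\dif z
=-\int\big(g(x,y)+g(y,x)\big)\langle v,\xi(x)\rangle\dif\mu .
\]
\end{lemma}
\begin{proof}
Suppose that $\xi$ is smooth. Along a flight, $\langle v,\nabla\xi\,v\rangle$ is the time derivative of $\langle v,\xi\rangle$. By Lemma~\ref{lem:flux}(ii) the left side equals
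\[
\int g(x,y)\big(\langle v,\xi(y)\rangle-\langle v,\xi(x)\rangle\big)\dif\mu .
\]
Now apply the reversal to the term containing $\xi(y)$. The general case follows by density, since by the trace theorem both sides are continuous on $H^1$.
\end{proof}

\subsection{The double-layer potential}

For $z\notin\partial K$ define the double-layer potential
\[
\phi(z)=\frac1\omega\int f(x)\,\frac{a(x,z)}{|x-z|^d}\,\sigma(\mathrm dx).
\]
Along a ray from $z$, the factor $a(\cdot,z)$ is negative at a point of entry and positive at a point of exit. So Lemma~\ref{lem:flux}(iii) gives
\begin{equation}\label{eq:phi}
\phi(z)=\begin{cases}\E[f(y)]&\text{if $z$ is in the interior of $K$},\\
\E[\delta\,1_{H}]&\text{if }z\notin K,\end{cases}
\end{equation}
where $H$ is the event that the ray $z+(0,\infty)v$ meets the interior of $K$. Outside the body, therefore, $\phi$ depends only on the increments of $f$ along chords.

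\begin{proposition}\label{prop:double}
We have
\[
B(f):=\int_K\E[f(x)f(y)]\dif z\le\int_{\R^d}\phi^2\dif z .
\]
\end{proposition}
\begin{proof}
Let $G(z)=|z|^{2-d}/((d-2)\omega)$, so that $\nabla G(z)=-z/(\omega|z|^d)$. For $h=x-y\ne0$ put
\[
M_{ij}(h)=\int_{\R^d}\partial_iG(z-x)\,\partial_jG(z-y)\dif z .
\]
As $d\ge3$, the integral of $|\nabla G(z-x)||\nabla G(z-y)|$ is finite, and by scaling it is a multiple of $|h|^{2-d}$.

To evaluate $M$, write $G=\int_0^\infty q_t\dif t$ with $q_t(z)=(4\pi t)^{-d/2}e^{-|z|^2/(4t)}$. Since $\int_0^\infty|\nabla q_t|\dif t=|\nabla G|$, Fubini's theorem applies. The semigroup property and the identity $t\,\partial_iq_t(h)=-h_iq_t(h)/2$ then give
\[
M_{ij}(h)=-\int_0^\infty\!\!\int_0^\infty\partial_{ij}q_{t+t'}(h)\dif t\dif t'
=-\int_0^\infty t\,\partial_{ij}q_t(h)\dif t=\tfrac12\partial_j\big(h_iG(h)\big).
\]
Thus $M$ is symmetric, its trace is $G$, and
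\begin{equation}\label{eq:M}
2M(h)=G(h)\,\mathrm{Id}-\frac{hh^\top}{\omega|h|^d}.
\end{equation}

Now define a matrix field by
\[
W_{ij}(z)=\int\partial_iG(z-x)\,f(x)\,n_j(x)\,\sigma(\mathrm dx),
\]
and note that $\mathrm{tr}\,W=\phi$. Surface area is monotone under inclusion of convex sets, so $\sigma$ gives mass at most $\omega t^{d-1}$ to a ball of radius $t$. Hence $|x-y|^{2-d}$ is integrable for $\sigma\otimes\sigma$, and we may integrate first in $z$ in any product of two entries of $W$. Using the symmetry of $M$, we get
\begin{align*}
\int_{\R^d}\phi^2=\int_{\R^d}\mathrm{tr}(W^2)&=\iint f(x)f(y)\,\langle n(x),M(x-y)n(y)\rangle\,\sigma(\mathrm dx)\sigma(\mathrm dy),\\
\int_{\R^d}|W|^2&=\iint f(x)f(y)\,G(x-y)\langle n(x),n(y)\rangle\,\sigma(\mathrm dx)\sigma(\mathrm dy).
\end{align*}
Substitute \eqref{eq:M} in the first line. Since $-\langle h,n(x)\rangle\langle h,n(y)\rangle=a(x,y)a(y,x)$, Lemma~\ref{lem:flux}(iv) yields
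\[
2\int_{\R^d}\phi^2=\int_{\R^d}|W|^2+B(f).
\]
Finally $|W|^2\ge\mathrm{tr}(W^2)$ pointwise, so $\int|W|^2\ge\int\phi^2$.
\end{proof}

The next estimate takes the place of velocity refreshment in the interior.

\begin{proposition}\label{prop:micro}
We have
\[
V(f):=\int_K\E\big[(f(y)-\phi(z))^2\big]\dif z\le\tfrac32\kappa D\,\I_-(f).
\]
\end{proposition}
\begin{proof}
Inside $K$ the points $x$ and $y$ have the same law, so $\E[f(y)^2]=\E[f(x)f(y)]+\frac12\E[\delta^2]$. By \eqref{eq:phi} and Proposition~\ref{prop:double},
\[
V(f)=\frac12\int_K\E[\delta^2]\dif z+B(f)-\int_K\phi^2\dif z
\le\frac12\int_K\E[\delta^2]\dif z+\int_{\R^d\setminus K}\phi^2\dif z .
\]
By Lemma~\ref{lem:flux}(iv), the first term on the right is at most $\frac12\kappa D\,\I_-(f)$.

For $z\notin K$, let $\theta(z)$ be the probability of $H$. A separating hyperplane shows that $\theta\le1/2$. If $z$ is at distance $\rho>D$ from a point of $K$, the directions that hit $K$ lie in a spherical cap whose angular radius has sine $D/\rho$. This cap has area at most that of a hemisphere of radius $D/\rho$, so $\theta(z)\le\frac12(D/\rho)^{d-1}$. Therefore, for $x\in\partial K$ and inward $v$,
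\[
\int_0^\infty\theta(x-tv)\dif t\le\frac{D}{2|v|}\Big(1+\frac1{d-2}\Big)\le\frac D{|v|}.
\]
By \eqref{eq:phi} and Cauchy--Schwarz, $\phi^2\le\theta\,\E[\delta^21_H]$ outside $K$. Lemma~\ref{lem:flux}(ii) now gives
\[
\int_{\R^d\setminus K}\phi^2\dif z\le\int\delta^2\int_0^\infty\theta(x-tv)\dif t\dif\mu\le\kappa D\,\I_-(f).\qedhere
\]
\end{proof}

\subsection{From the interior to the boundary}

We now apply Lemma~\ref{lem:ibp} twice. The first vector field comes from Lemma~\ref{lem:neumann}. The second is $\xi(z)=z$, the multiplier of the virial and Rellich identities. For $s>0$ put
\[
A(s)=\frac{4(d\sqrt s+D)^2}{r^2}+\frac{20\sqrt d\,D}{r}.
\]
In what follows $\Pi_s$ acts on the restriction of $\phi$ to $K$.

\begin{proposition}\label{prop:main}
For every $s>0$,
\begin{gather}
\frac{2d}r\int_K\E\big[(f(y)-\Pi_s\phi)^2\big]\dif z\le\Big(A(s)-\frac{4D^2}{r^2}\Big)\I_-(f),\label{eq:bulk}\\
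\|f\|_{\partial K}^2\le A(s)\,\I_-(f)+\frac{2d}r\|\Pi_s\phi\|_K^2 .\label{eq:main}
\end{gather}
\end{proposition}
\begin{proof}
Put $\psi=\phi-\Pi_s\phi$ and take $\xi$ from Lemma~\ref{lem:neumann}. By \eqref{eq:geom},
\begin{equation}\label{eq:trace}
r\|\xi\|_{\partial K}^2\le\int_K\mathrm{div}(z|\xi|^2)\dif z\le(d\,s+2D\sqrt s)\,\|\psi\|_K^2 .
\end{equation}
Apply Lemma~\ref{lem:ibp} with $g(x,y)=f(y)$. On the right, $g(x,y)+g(y,x)=2f(x)+\delta$. Since $\xi$ is tangential, the term $2f(x)$ contributes nothing, by the first line of \eqref{eq:moments}. By the second line, the right side is at most $\I_-(f)^{1/2}\|\xi\|_{\partial K}$.

On the left, $\langle v,\nabla\xi\,v\rangle$ has mean $\psi$ and variance $2|\nabla\xi|^2$ under $p$. Since $\int_K\phi\psi=\|\psi\|_K^2$, the left side is at least $\|\psi\|_K^2-\sqrt{2V(f)}\,\|\psi\|_K$. With \eqref{eq:trace} this gives
\[
\|\psi\|_K^2\le4V(f)+\frac2r(d\,s+2D\sqrt s)\,\I_-(f).
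\]
The integral in \eqref{eq:bulk} equals $V(f)+\|\psi\|_K^2$. By Proposition~\ref{prop:micro}, the left side of \eqref{eq:bulk} is therefore at most
\[
\Big(\frac{15\,d\kappa D}r+\frac{4d^2s+8dD\sqrt s}{r^2}\Big)\I_-(f).
\]
As $15\,d\kappa\le20\sqrt d$, this proves \eqref{eq:bulk}.

Next apply Lemma~\ref{lem:ibp} with $g(x,y)=f(x)f(y)$ and $\xi(z)=z$. The speed is independent of the direction, so the left side is $d\,B(f)$. Writing $f(y)=f(x)+\delta$ and using \eqref{eq:moments} and \eqref{eq:geom},
\begin{align*}
d\,B(f)&=\int f(x)^2\langle x,n(x)\rangle\,\sigma(\mathrm dx)-2\int f(x)\,\delta\,\langle v,x\rangle\dif\mu\\
&\ge r\|f\|_{\partial K}^2-2D\|f\|_{\partial K}\,\I_-(f)^{1/2}
\ \ge\ \frac r2\|f\|_{\partial K}^2-\frac{2D^2}r\I_-(f).
\end{align*}
On the other hand,
\[
B(f)\le\int_K\E[f(y)^2]\dif z=\int_K\E\big[(f(y)-\Pi_s\phi)^2\big]\dif z+\|\Pi_s\phi\|_K^2 .
\]
These two inequalities and \eqref{eq:bulk} give \eqref{eq:main}.
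\end{proof}

\section{The spectral gap for general convex bodies}\label{sec:gap}

Proposition~\ref{prop:main} keeps the non-trivial spectrum of $P$ away from $1$. We must also keep it away from $-1$, because in a thin slab the particle nearly alternates between two faces. For this we use two-dimensional sections of $K$, together with the following lemma, which is proved in Appendix~\ref{app:plane}.

\begin{lemma}\label{lem:plane}
Let $\Sigma$ be a planar convex body of area $|\Sigma|$ and diameter $L$, and let $\E_\Sigma$ denote the average over directions in its plane. For every bounded Borel $f$ on $\partial\Sigma$,
\[
\int_\Sigma\E_\Sigma[f(y)^2]\dif z\le C\,\frac{L^3}{|\Sigma|}\int_\Sigma\E_\Sigma\Big[\frac{(f(x)+f(y))^2}{|x-y|}\Big]\dif z .
\]
\end{lemma}

\begin{theorem}\label{thm:gap}
There is a universal constant $c>0$ such that, for every convex body $K\subset\R^d$ with $d\ge3$, the absolute spectral gap of the stochastic billiard satisfies
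\[
\gamma\ge\frac{c\,r^2}{d^2\,\CP}.
\]
If the initial state has density $f_0$ with respect to $\bar\sigma$, then after $t$ steps the total variation distance to $\bar\sigma$ is at most $\|f_0\|_2\,e^{-\gamma t}$.
\end{theorem}
\begin{proof}
The second statement follows from the definition of $\gamma$ and Cauchy--Schwarz. For the first, it suffices to consider bounded $f$. Put $A=A(\CP)$. By \eqref{eq:radii},
\[
A\le\Big(4\cdot\frac{121}9+20\cdot\frac{32}9\Big)\frac{d^2\CP}{r^2}\le\frac{125\,d^2\CP}{r^2}.
\]

\emph{The upper end of the spectrum.} Subtracting a constant from $f$ subtracts the same constant from $\phi$ inside $K$, and does not change $\I_-(f)$. We may therefore arrange that $\Pi_{\CP}\phi=0$. Then \eqref{eq:main} and \eqref{eq:I} give
\begin{equation}\label{eq:poincare}
\mathrm{Var}_{\bar\sigma}(f)\le\frac{125\,d^2\CP}{r^2}\,(f,f-Pf).
\end{equation}

\emph{The lower end of the spectrum.} Apply Proposition~\ref{prop:main} to $|f|$ with $s=\CP$, and note that $\I_-(|f|)\le\I_+(f)$. We obtain a constant $\beta$ such that
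\begin{equation}\label{eq:abs}
\begin{gathered}
\frac{2d}r\int_K\E\big[(|f(y)|-\beta)^2\big]\dif z\le A\,\I_+(f),\\
\|f\|_{\partial K}^2\le A\,\I_+(f)+\frac{2d}r\beta^2|K| .
\end{gathered}
\end{equation}
It remains to bound $\beta$.

Choose a uniformly random two-dimensional subspace $E$, and give $u\in E^\perp$ Lebesgue measure. This defines a measure $\mathrm d\Sigma$ on the sections $\Sigma=K\cap(E+u)$ that meet the interior of $K$. A uniform direction in $E$ is uniform in $\R^d$. So for $g\ge0$, Fubini's theorem gives
\begin{equation}\label{eq:slice}
\int\!\int_\Sigma\E_\Sigma[g(z,x,y)]\dif z\dif\Sigma=\int_K\E[g(z,x,y)]\dif z .
\end{equation}
In particular $\nu(\mathrm d\Sigma)=|\Sigma|\dif\Sigma/|K|$ is a probability measure. We show that a typical section under $\nu$ is not too thin.

The integral $\int_\Sigma\E_\Sigma[|x-y|^{-1}]\dif z$ is the mean width of $\Sigma$, which is at least $2L/\pi$. By \eqref{eq:slice}, Lemma~\ref{lem:flux}(iv) and \eqref{eq:geom},
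\[
\int\frac L{|\Sigma|}\dif\nu\le\frac\pi2\cdot\frac{\kappa c_0S}{|K|}\le\frac{\kappa d}r .
\]
Let $b$ be the barycentre of $K$. One endpoint $x$ of a diameter of $\Sigma$ is at distance at least $L/2$ from $b$. The set $x+\frac14(\Sigma-x)$ has area $|\Sigma|/16$ and is at distance at least $L/4$ from $b$. Hence
\[
\int L^2\dif\nu\le\frac{256}{|K|}\int_K|z-b|^2\dif z\le256\,d\,\CP .
\]
By Markov's inequality, there is a set $\mathcal G$ of sections with $\nu(\mathcal G)\ge1/2$ on which $L^3/|\Sigma|\le C\kappa d^2\CP/r$.

Integrate Lemma~\ref{lem:plane} over $\mathcal G$. Using \eqref{eq:slice}, Lemma~\ref{lem:flux}(iv) and $d\kappa^2\le3/2$, we get
\[
\int_{\mathcal G}\int_\Sigma\E_\Sigma[f(y)^2]\dif z\dif\Sigma
\le\frac{C\kappa d^2\CP}r\,\kappa\,\I_+(f)\le\frac{Cd\,\CP}r\,\I_+(f).
\]
Now integrate the inequality $\beta^2\le2f(y)^2+2(|f(y)|-\beta)^2$ in the same way. By the first line of \eqref{eq:abs},
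\[
\tfrac12\beta^2|K|\le\Big(\frac{Cd\,\CP}r+\frac{rA}d\Big)\I_+(f).
\]
The second line of \eqref{eq:abs} and \eqref{eq:I} then give
\[
\|f\|_2^2\le\frac{Cd^2\CP}{r^2}\,(f,f+Pf).
\]
Since $P$ is self-adjoint, this and \eqref{eq:poincare} prove the theorem.
\end{proof}

The order in Theorem~\ref{thm:gap} cannot be improved. The following is proved in Appendix~\ref{app:box}.

\begin{proposition}\label{prop:box}
Let $d\ge5$, $\ell\ge1$ and $K=[-1,1]^{d-1}\times[-\ell,\ell]$, so that $r=1$ and $\CP=4\ell^2/\pi^2$. Then
\[
\gamma\le\frac{96}{(d-3)(d-4)\,\ell^2}.
\]
\end{proposition}

\begin{remark}
An isotropic body has $r\ge1$, and $\CP\le C$ by \cite{BKL,BK}. Hence $\gamma\ge c/d^2$. The gap is unchanged by dilations, so the cube shows that the worst relaxation time among isotropic bodies has order exactly $d^2$.
\end{remark}

\subsection{The case of bounded curvature}

Dieker and Vempala \cite{DV} assume that every boundary point lies on a ball of radius $1/\mathcal C$ contained in $K$. By a conductance argument they obtain a warm-start mixing time of order $\mathcal C^2d^2D^2$. Under their assumption $r\ge1/\mathcal C$, and always $\CP\le D^2/\pi^2$, so Theorem~\ref{thm:gap} contains this bound. It replaces the smallest radius of curvature by the inradius, and the squared diameter by the Poincar\'e constant. The second change matters even for smooth bodies. For the unit ball $\CP$ has order $1/d$, and the bound falls from $d^2$ to $d$.

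\section{Mixing without a warm start}\label{sec:cold}

The simplest way to start the chain is to cast a random ray from an interior point. The resulting density can be exponentially large in $d$, so a direct use of Theorem~\ref{thm:gap} loses a factor of $d$. We can do better by using Proposition~\ref{prop:main} at all scales $s$. The iteration below follows the spectral profile method \cite{GMT}.

\begin{theorem}\label{thm:cold}
Let $z\in K$ be at distance $\eta>0$ from $\partial K$, and start the stochastic billiard where a uniformly random ray from $z$ leaves $K$. For $0<\varepsilon<1$, the law after $t$ steps is within $\varepsilon$ of $\bar\sigma$ in total variation whenever
\[
t\ge C\,d^2\Big(1+\frac{\CLS}{r^2}\Big)\log\frac{dD}{\eta\,\varepsilon}.
\]
\end{theorem}
\begin{proof}
Put $N=dD/r\ge6$. For bounded $f$, Jensen's inequality, Lemma~\ref{lem:flux} and \eqref{eq:geom} give
\[
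\frac1{|K|}\int_K|\phi|^{3/2}\dif z\le\frac{\kappa Dc_0S}{|K|}\|f\|_{3/2}^{3/2}\le N\|f\|_{3/2}^{3/2}.
\]
Divide \eqref{eq:main} by $S$ and apply Lemma~\ref{lem:lsi}. Since $2d|K|/(rS)\le N$, we obtain
\begin{equation}\label{eq:nash}
\|f\|_2^2\le A(s)\,(f,f-Pf)+N^3\,2^{\CLS/s}\,\|f\|_{3/2}^2 .
\end{equation}

Let $f_t=P^tf_0$ be the density after $t$ steps, and let $h_t=\log\|f_t\|_2^2$, which is non-increasing. By Lemma~\ref{lem:flux}(iii), $f_0\le S/(\omega\eta^{d-1})\le(D/\eta)^{d-1}$. Thus $h_0\le d\log(D/\eta)$.

We apply \eqref{eq:nash} to $f=f_t+f_{t+1}$. Both terms are non-negative, so $\|f\|_2\ge\|f_t\|_2$. By H\"older's inequality, $\|f\|_{3/2}\le2\|f_t\|_{3/2}\le2\|f_t\|_2^{2/3}$. Also $(1+\lambda)^2(1-\lambda)\le2(1-\lambda^2)$ on $[-1,1]$, so
\[
(f,f-Pf)\le2\big(\|f_t\|_2^2-\|f_{t+1}\|_2^2\big).
\]
After dividing by $e^{h_t}$, inequality \eqref{eq:nash} becomes
\[
1\le2A(s)\big(1-e^{h_{t+1}-h_t}\big)+4N^3\,2^{\CLS/s}\,e^{-h_t/3}.
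\]

Suppose that $h_t\ge30\log N$, and take $s=6\CLS/h_t$. The last term is then at most $4N^3e^{-h_t/6}\le1/2$, so $h_t-h_{t+1}\ge1/(4A(s))$. We have $4A(s)\le\Psi'(h_t)$, where
\[
\Psi(h)=\frac{192\,d^2\CLS}{r^2}\log h+\Big(\frac{32D^2}{r^2}+\frac{80\sqrt d\,D}r\Big)h .
\]
As $\Psi$ is concave, $\Psi(h_t)$ falls by at least $1$ at each such step. So either $h_0<30\log N$, or $h_t$ is below this level after at most $\Psi(h_0)+1$ steps. In the second case, $D^2\le45\,d\,\CLS$ and the bound on $h_0$ give
\[
\Psi(h_0)\le Cd^2\Big(1+\frac{\CLS}{r^2}\Big)\log\frac{dD}\eta .
\]

From then on $\|f_t\|_2\le N^{15}$. By Theorem~\ref{thm:gap}, a further $\lceil\gamma^{-1}\log(N^{15}/\varepsilon)\rceil$ steps suffice. This is within the stated bound because $\CP\le\CLS$ and $\eta\le r$.
\end{proof}

\begin{remark}
Every convex body has $\CLS\le CD^2$ \cite{FK}, and isotropic bodies have $\CLS\le CD$ \cite{LeeV}. Up to the logarithm, Theorem~\ref{thm:cold} thus gives $d^2D^2/r^2$ steps in general and $d^2D$ steps in isotropic position. For the cube $[-1,1]^d$ we have $\CLS\le C$ by tensorisation, and a ray from the centre leads to mixing in $O(d^2\log(d/\varepsilon))$ steps.
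\end{remark}

\section{Other boundary kernels}\label{sec:kernels}

The stochastic billiard draws a fresh velocity from $l_x$ at every impact. The condition of \cite{CPWF} allows more: one may reverse the incoming velocity and then apply any kernel that leaves $l_x$ invariant. We now show that Theorem~\ref{thm:gap} gives a rate for every such rule that forgets part of the velocity.

In this section we retain only the direction of $v$. The state is a pair $(x,v)$. One step moves it to $(y,v')$ with $v'\sim Q_y(\cdot\,|\,{-v})$, where $(Q_x)$ is a measurable family of Markov kernels on inward directions. Let $T$ be the transition operator, and let $\|\cdot\|$ be the norm of $L^2(\bar\mu)$, where $\bar\mu=\mu/(c_0S)$.

\begin{assumption}\label{ass:kernel}
There is $\alpha\in(0,1]$ such that, for every regular $x$, the kernel $Q_x$ leaves $l_x$ invariant and $\mathrm{Var}_{l_x}(Q_xg)\le(1-\alpha)\mathrm{Var}_{l_x}(g)$ for all $g\in L^2(l_x)$.
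\end{assumption}

\begin{theorem}\label{thm:kernels}
Under Assumption~\ref{ass:kernel}, every $g\in L^2(\bar\mu)$ of mean zero satisfies
\[
\|T^2g\|^2\le\Big(1-\frac{\alpha\gamma}3\Big)\|g\|^2 .
\]
\end{theorem}
\begin{proof}
Let $J$ be composition with the reversal, which is an isometry by Lemma~\ref{lem:flux}(i). Then $T=JQ$. Let $R$ be the orthogonal projection that subtracts from a function its conditional mean given $x$. The assumption gives $\|Tg\|^2\le\|g\|^2-\alpha\|Rg\|^2$. Applying this twice,
\[
\|T^2g\|^2\le\|g\|^2-\alpha\big(\|Rg\|^2+\|RTg\|^2\big).
\]
Put $f=g-Rg$, a function of $x$ with mean zero. The conditional mean of $Jf$ given $x$ is $Pf$, and $Tg=Jf+TRg$. Hence
\[
\gamma\|f\|^2\le\|f\|^2-\|Pf\|^2=\|RJf\|^2\le2\|RTg\|^2+2\|Rg\|^2 .
\]
Since $\|g\|^2=\|f\|^2+\|Rg\|^2$ and $\gamma\le1$, we get $\gamma\|g\|^2\le3(\|Rg\|^2+\|RTg\|^2)$.
\end{proof}

A kernel that preserves $l_x$ satisfies Assumption~\ref{ass:kernel} whenever $Q_x(\cdot\,|v)\ge\alpha\,l_x$ for all $v$. One example is Maxwell's wall, which reflects diffusely with probability $\alpha$ and specularly otherwise. Another is the Metropolis--Hastings kernel of \cite[Section 6.1]{CPWF}, with uniform proposals on the sphere. The cosine law has density at most $1/(c_0\kappa)\le\sqrt{2\pi d}$ with respect to the proposal, so there we may take $\alpha=(2\pi d)^{-1/2}$. Neither example needs refreshment in the interior.

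\section{Discussion}\label{sec:disc}

We have shown that edges and corners do not slow down the stochastic billiard. Its relaxation time is controlled by the inradius and by the Poincar\'e constant of the solid body, with the best possible power of the dimension. For a polytope with $m$ facets a step costs $O(md)$ arithmetic operations. Theorem~\ref{thm:cold} therefore shows that the original shake-and-bake algorithm runs in time polynomial in $m$, $d$, $D/r$ and $\log(D/(\eta\varepsilon))$. By Proposition~\ref{prop:box}, a polynomial dependence on the aspect ratio is unavoidable for this chain.

The argument has two technical limitations. It needs $d\ge3$, because in the plane the double-layer potential need not be square integrable at infinity. Also, the constant in \eqref{eq:poincare} is explicit, but the constant at the lower end of the spectrum comes from a compactness argument for planar bodies.

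Two questions seem worth pursuing. The first is whether the chain started from the barycentre of any isotropic body mixes in $d^2$ steps up to logarithms. Theorem~\ref{thm:cold} gives this only when $\CLS/r^2$ is at most polylogarithmic. The second concerns Maxwell's wall. The bound in Theorem~\ref{thm:kernels} worsens as $\alpha$ decreases, whereas the results of \cite{EL,LPST} suggest that mostly specular reflection should be faster. We expect that a choice of $\alpha$ of order $1/d$ gives relaxation in about $d$ impacts on isotropic bodies, but we have not proved this.

\appendix

\section{The flux measure: Proof of Lemma~\ref{lem:flux}}\label{app:flux}

Fix $v\ne0$, and let $O$ be the orthogonal projection of the interior of $K$ onto $v^\perp$. The line through a point of $O$ in direction $v$ has one point of entry and one point of exit. A regular point $x$ is a point of entry exactly when $\langle v,n(x)\rangle<0$, and a point of exit exactly when $\langle v,n(x)\rangle>0$.

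The boundary $\partial K$ is a Lipschitz surface, on which the projection has Jacobian $|\langle v,n\rangle|/|v|$. Its irregular points project to a null set. By the area formula, the measure $|\langle v,n\rangle|\,\sigma$ on points of entry projects to $|v|$ times Lebesgue measure on $O$. The same holds for points of exit. Integrating over $v$ and using the symmetry of $p$ gives (i). Fubini's theorem on $O\times\R v$ gives (ii).

The map $y\mapsto(y-z)/|y-z|$ is locally Lipschitz on $\partial K\setminus\{z\}$, with Jacobian $|a(y,z)|/|y-z|^d$. The area formula for this map is (iii).

By (ii), $\int_K\E[g]\dif z=\int\tau g\dif\mu$. Since $\tau=|x-y|/|v|$ and the speed is independent of the chord, this gives the first equality in (iv). For the second, note that $\tau\langle v,-n(x)\rangle=a(x,y)$, and apply (iii) to rays from $x$.\qed

\section{Planar bodies: Proof of Lemma~\ref{lem:plane}}\label{app:plane}

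In this appendix $\sigma$, $n$ and $a$ refer to $\Sigma\subset\R^2$, and $b$ is its barycentre. Put $k(x,y)=a(x,y)a(y,x)$. The divergence theorem, applied to the field $z\mapsto a(x,z)(z-x)$, gives
\[
m(x):=\int k(x,y)\,\sigma(\mathrm dy)=3|\Sigma|\,a(x,b).
\]
We first show that
\begin{equation}\label{eq:planar}
\iint k(x,y)\big(f(x)+f(y)\big)^2\sigma(\mathrm dx)\sigma(\mathrm dy)\ge c\int f^2m\dif\sigma .
\end{equation}

The measure $a(x,y)\,\sigma(\mathrm dx)$ is twice the area swept out by the segment from $y$ to $x$. An invertible affine map therefore multiplies both sides of \eqref{eq:planar} by the square of its determinant, and we may assume that $\Sigma$ is isotropic. Isotropic planar bodies lie between the discs of radii $1$ and $3$, and form a compact family in the Hausdorff metric.

Parametrise the boundary by $x(t)=\rho(t)(\cos t,\sin t)$. The functions $\rho$ are uniformly Lipschitz on this family. In the parameter $t$, the measures $k\,\sigma\otimes\sigma$ and $m\,\sigma$ have densities
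\begin{align*}
\tilde k(s,t)&=\det\big(x(s)-x(t),x'(s)\big)\det\big(x(t)-x(s),x'(t)\big),\\
\tilde m(t)&=3|\Sigma|\,\rho(t)^2 .
\end{align*}
Let $U_\Sigma$ be the operator on $L^2[0,2\pi]$ with kernel $\tilde k(s,t)/\sqrt{\tilde m(s)\tilde m(t)}$. This kernel is symmetric and uniformly bounded. With $u=f\sqrt{\tilde m}$, inequality \eqref{eq:planar} reads $2\langle u,u+U_\Sigma u\rangle\ge c\langle u,u\rangle$.

If $\Sigma_j\to\Sigma$, the gauge functions converge. Since they are convex, their gradients converge almost everywhere, and so $\rho_j'\to\rho'$ almost everywhere. By dominated convergence $U_{\Sigma_j}\to U_\Sigma$ in Hilbert--Schmidt norm. The bottom of the spectrum of $\mathrm{Id}+U_\Sigma$ is thus a continuous non-negative function on a compact family. It suffices to show that it never vanishes.

Suppose that it vanishes for some $\Sigma$. As $U_\Sigma$ is compact, there is a non-zero $f\in L^2(\sigma)$ with $f(x)=-f(y)$ for almost every pair such that $k(x,y)>0$. For regular points, $k(x,y)>0$ exactly when $n(x)\ne n(y)$. The law of $n$ under $\sigma$ is not concentrated on two points, because $\Sigma$ is bounded and has interior. So for each regular $x$, the pairs $(y,y')$ for which $n(x),n(y),n(y')$ are distinct have positive measure. For almost every $x$ we then find a pair with
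\[
f(x)=-f(y)=f(y')=-f(x).
\]
Hence $f=0$ almost everywhere. This contradiction proves \eqref{eq:planar}.

We return to a general $\Sigma$. Let $w(y)$ be its width in the direction $n(y)$. The barycentre of a planar convex body is at least a third of the width away from each supporting line, so $w(y)\le3a(y,b)$. The function $z\mapsto a(y,z)/|y-z|^2$ has integral $\pi$ along each line parallel to the tangent at $y$ and on the side of $\Sigma$. By Lemma~\ref{lem:flux}(iii),
\[
\int_\Sigma\E_\Sigma[f(y)^2]\dif z\le\frac12\int f^2w\dif\sigma\le\frac1{2|\Sigma|}\int f^2m\dif\sigma .
\]
By Lemma~\ref{lem:flux}(iv) and $|x-y|\le L$, the left side of \eqref{eq:planar} is at most
\[
2\pi L^3\int_\Sigma\E_\Sigma\Big[\frac{(f(x)+f(y))^2}{|x-y|}\Big]\dif z .
\]
Combining the last two bounds with \eqref{eq:planar} proves the lemma.\qed

\section{Boxes: Proof of Proposition~\ref{prop:box}}\label{app:box}

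Take $f(x)=x_d$. Under $\bar\sigma$ it has mean zero and variance at least $\ell^2/3$, and
\[
(f,f-Pf)=\frac12\int\tau^2v_d^2\dif\bar\mu,\qquad\bar\mu=\frac{\mu}{c_0S}.
\]
Condition on the facet containing $x$. The pairs $(x_i,v_i)$ are then independent, and $v_d^2$ has mean at most $2$. For at least $d-2$ indices $i<d$, the coordinate $x_i$ is uniform on $[-1,1]$ and $v_i$ is an independent standard Gaussian.

For such an index, let $\tau_i$ be the time at which $x_i+tv_i$ leaves $[-1,1]$. Given $v_i$, the probability that $\tau_i>t$ is $(1-t|v_i|/2)_+$. The density of $|v_i|$ is at most $1$, so
\[
\mathbb P(\tau_i>t)\le\int_0^1(1-tu/2)_+\dif u\le\frac1{1+t/4}.
\]
The minimum of these times is at least $\tau$ and is independent of $v_d$. Therefore
\[
(f,f-Pf)\le\int_0^\infty\frac{2t}{(1+t/4)^{d-2}}\dif t=\frac{32}{(d-3)(d-4)} .
\]
Dividing by the variance of $f$ gives the bound on $\gamma$.\qed

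\end{document}
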